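# Local solutions of semidefinite programs on sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three semidefinite relaxations on random graphs of bounded average degree: those of maximum cut and minimum bisection, and the Lovász theta function. On Erdős–Rényi graphs, and more generally on uniform graphs with prescribed degrees, we prove that their normalised values converge and that local algorithms approach the limits arbitrarily well. The proof builds a dual certificate on the limiting tree by message passing, then carries it to the finite graph by resampling edges in groups. We also show that on $G(n,d/n)$ both cut relaxations have value $2\sqrt d-\frac{5}{4\sqrt d}+O(1/d)$ per vertex. This closes the second-order gap between the bounds of Fan and Montanari.

**Keywords:** Semidefinite programming, sparse random graphs, local algorithms, unimodularity.

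**Mathematics Subject Classification:** 05C80, 60C05, 68W20, 90C22.

## 1 Introduction

Semidefinite relaxations have been used to bound hard graph parameters since the work of Lovász [16] on the theta function $\vartheta$ and of Goemans and Williamson [11] on the maximum cut. For a graph $G=(V,E)$ with $n$ vertices and adjacency matrix $A$, the two basic programs for cuts are

$$\mathrm{SDP}^-(G)=\max_X\,\langle -A,X\rangle,\qquad \mathrm{SDP}^+(G)=\max_X\,\Big\langle A-\frac dn\mathbf 1\mathbf 1^{\mathsf T},X\Big\rangle .$$

Here $X$ ranges over positive semidefinite matrices with unit diagonal, and $d>0$ is a parameter. The Goemans–Williamson bound is $|E|/2+\mathrm{SDP}^-/4$, while $\mathrm{SDP}^+$ relaxes minimum bisection and is used in community detection [14]. On $G(n,d/n)$ with $d$ large, Montanari and Sen [19] proved that $\mathrm{SDP}^+/n=2\sqrt d+o(\sqrt d)$. Coja-Oghlan [7] showed that $\vartheta/n$ is of order $1/\sqrt d$.

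Fan and Montanari [9] then asked how well local algorithms solve such programs. For $d>1$, they bounded $\mathrm{SDP}^+/n$ above by $2\sqrt d\,(1-\frac1{2d})$ and gave a local algorithm within a factor $8/9$ of this bound. A second algorithm, based on harmonic measure, reaches $2\sqrt d\,(1-\frac5{8d}+o(\frac 1d))$. To our knowledge, it has remained open whether local algorithms are asymptotically optimal, and even whether the three normalised values converge.

The obstacle is the dual certificate. On random regular graphs it comes from Friedman's theorem [10]. On random lifts of a fixed graph it comes from the theorem of Bordenave and Collins [6], see [20]. On an Erdős–Rényi graph, a good certificate must depend on the neighbourhood of each vertex, so it is correlated with the matrix it has to dominate.

Our approach is the one that Enriquez, Liu, Ménard and Perchet [8] developed for maximum weight matchings, in the spirit of the objective method [2]. They pose the problem on the limiting tree and certify optimality there with messages on directed edges, which need not be explicit. They return to the finite graph by conditioning on a large ball of its universal cover.

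One step of this scheme fails for semidefinite programs. The proper two-colouring of a tree is unimodular and cuts every edge, so the optimum over all unimodular solutions is too large. We optimise over local solutions instead, and use the randomness of the graph to show that their certificates remain valid.

We treat a class of programs containing the three examples. A *labelling* of $G$ is a family $x=(x_v)_{v\in V}$ of vectors in a real Hilbert space with a distinguished unit vector $e$. It is *admissible* if $|x_v|\le1$ for all $v$. Fix concave Lipschitz functions $a:\mathbb R^2\to\mathbb R$ and $b:\mathbb R\to\mathbb R$, and $\gamma\ge0$. Set

$$\mathrm{val}(G,x)=\frac1n\sum_{v}a\big(|x_v|^2,\langle e,x_v\rangle\big)+\frac1n\sum_{uv\in E}b\big(\langle x_u,x_v\rangle\big)-\gamma\Big|\frac1n\sum_v x_v\Big|^2 ,$$

and let $\mathrm{OPT}(G)$ be the maximum over admissible labellings.

In a *local rule*, each vertex computes its vector from a ball of fixed radius around it (Definition 2.1). We write $\mathrm{OPT}_{\rm loc}(\mathbb T)$ for the supremum of the values of admissible local rules on a random tree $\mathbb T$.

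**Theorem 1 (Convergence of the optimum and optimality of local rules).** *Let $G_n=(V_n,E_n)$ be a random simple graph on $n$ vertices such that:*

- *conditionally on its degree sequence, $G_n$ is uniform;*
- *$G_n$ converges locally in probability to a unimodular Bienaymé–Galton–Watson (UBGW) tree $\mathbb T$ with degree law $\pi$;*
- *$\pi$ has finite mean, and $2|E_n|/n$ converges in probability to this mean.*

*Then $\mathrm{OPT}(G_n)\to\mathrm{OPT}_{\rm loc}(\mathbb T)$ in probability. In particular, for every $\delta>0$, some local rule has value at least $\mathrm{OPT}(G_n)-\delta$ with high probability.*

**Corollary 1.** *For every $d>0$ and $G_n=G(n,d/n)$, the ratios $\mathrm{SDP}^-(G_n)/n$, $\mathrm{SDP}^+(G_n)/n$ and $\vartheta(G_n)/n$ converge in probability to constants. Each constant is approached arbitrarily well by local rules.*

Write $\mathrm{sdp}^\pm(d)$ for the first two limits. We have no closed form for them, but the certificates are explicit enough to give the second term for large $d$.

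**Theorem 2 (Large degree expansion).** *As $d\to\infty$,*

$$\mathrm{sdp}^\pm(d)=2\sqrt d-\frac{5}{4\sqrt d}+O(1/d).$$

Thus the harmonic measure bound of [9] is sharp at this order, and the upper bound of [9] is not.

Several ingredients come from earlier work. We use a weighted Ihara–Bass identity for hypergraphs, due to Watanabe and Fukumizu [21]; Fan and Montanari used the identity for graphs to build their dual witness. The resampling of edges with equal neighbourhoods comes from Bordenave and Caputo [5]. Our count of non-backtracking walks follows Bordenave [4] and Mohanty, O'Donnell and Paredes [17], and the degree weights in Theorem 2 are those of Hoory [13]. The new device is to centre the adjacency matrix inside random groups of edges. This centring is large in operator norm, but it is negligible on any labelling chosen before the groups.

Other recent locality results include those of Kang and Liu [15] for monomer-dimer ground states, and of Montanari and Ren [18] for Ising free energies under a spectral condition.

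**Organisation of the paper.** Section 2 defines local rules and the colouring of edges by their neighbourhoods. Section 3 constructs certificates on the limiting tree. Section 4 transfers them to finite graphs and proves Theorem 1. Section 5 derives Corollary 1 and Theorem 2, and Section 6 lists some open directions.

## 2 Local solutions on unimodular trees

### 2.1 Rooted graphs and local convergence

Local convergence in probability means that, for every $R$, the empirical law of the balls $B_R(v)$ in $G_n$ converges in probability to the law of the ball around the root $o$ of $\mathbb T$. The limit is *unimodular*: for every nonnegative function $f$ of a doubly rooted tree,

$$\mathbb E\sum_v f(o,v)=\mathbb E\sum_v f(v,o).$$

Consequently, a property that holds almost surely at the root holds almost surely at every vertex [1, Lemma 2.3].

A *vertex function* is a measurable function of the rooted tree. An *edge function* is a measurable function of the tree rooted at a directed edge. Edge functions are integrated against the measure $f\mapsto\mathbb E\sum_{v\sim o}f(o,v)$, which is invariant under reversal.

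In a UBGW tree the degrees are independent. The root has degree law $\pi$, and the other vertices have the size-biased law, whose expectation we denote by $\hat{\mathbb E}$. The graph $G(n,d/n)$ satisfies the hypotheses of Theorem 1 with $\pi$ the Poisson law of mean $d$, see [12].

### 2.2 Local rules

**Definition 2.1.** A *local rule* of depth $R$ consists of an integer $k$ and two $\mathbb R^k$-valued functions $\varphi$ and $\chi$. The vector $\varphi(v)$ depends on the isomorphism class of $(B_R(v),v)$. The vector $\chi(v,z)$ depends on that of $(B_R(v),v,z)$, and vanishes if $z\notin B_R(v)$. The rule produces the labelling

$$x_v=\varphi(v)\oplus\big(\chi(v,z)\big)_{z\in V}\in\mathbb R^k\oplus(\mathbb R^k)^V,$$

with $e$ the first basis vector of the first summand. It is *admissible* if $|x_v|\le1$ in every graph.

Taking scalar products with a standard Gaussian vector turns a rule into a randomised algorithm with real outputs. This algorithm uses independent labels at the vertices, as in [9], together with $k$ Gaussian variables shared by all vertices. This finite common seed is not part of the definition in [9].

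The value of a rule on $\mathbb T$ is

$$\mathrm{val}(\mathbb T,x)=\mathbb E\Big[a\big(|x_o|^2,\langle e,x_o\rangle\big)+\frac12\sum_{v\sim o}b\big(\langle x_o,x_v\rangle\big)\Big]-\gamma\,|\mathbb E\varphi(o)|^2 .$$

Under the hypotheses of Theorem 1, every admissible rule satisfies

$$\mathrm{val}(G_n,x)\to\mathrm{val}(\mathbb T,x)\quad\text{in probability}.\tag{1}$$

Indeed, the first two terms are averages of local functions bounded by a multiple of $1+\deg v$, and the mean degree converges. In the last term, $\chi$ contributes at most $\gamma$ times the proportion of pairs of vertices within distance $2R$, which tends to zero.

### 2.3 Types and colours

From here until the last step of Section 4.3, all degrees are at most $\Delta$, and $\mathbb T$ is any unimodular tree with this property.

We view a multigraph as a pairing $h\mapsto\bar h$ of half-edges. A half-edge at $u$ paired with one at $v$ is identified with the directed edge $u\to v$.

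Let $\tau_0(h)$ be the tree with one vertex. Let $\tau_{k+1}(h)$ be the rooted tree whose subtrees are the $\tau_k(\bar h')$, for the half-edges $h'\ne h$ at the same vertex as $h$. The *type* $t_{k+1}(v)$ is built in the same way from all the half-edges at $v$. Thus $t_k(v)$ is the ball of radius $k$ in the universal cover.

The *colour* of depth $R$ of $h$ is $c(h)=(\tau_R(h),\tau_R(\bar h))$, and $\bar c$ denotes the reversed pair. There are finitely many types and colours of each depth. The colour $c(h)$ determines $t_R$ at both endpoints, and $t_{R+1}(v)$ determines the multiset of colours at $v$.

**Lemma 2.2.** *If another pairing $h\mapsto h^*$ satisfies $\tau_R(h^*)=\tau_R(\bar h)$ for all $h$, it has the same colours of depth $R$ and the same types $t_{R+1}$.*

*Proof.* For $k\le R$, the tree $\tau_k$ is a truncation of $\tau_R$, so $\tau_k(h^*)=\tau_k(\bar h)$. Induction on $k$ shows that the two pairings define the same $\tau_k$ for $k\le R+1$. The claims follow. ∎

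## 3 Certificates on unimodular trees

Given a bounded vertex function $\lambda$ and a bounded symmetric edge function $J$, let $M=M(\lambda,J)$ be the operator on $\ell^2(\mathbb T)$ with entries $M_{vv}=\lambda_v$ and $M_{uv}=-J_{uv}$ for $u\sim v$. We show that an inequality satisfied by all local rules makes $M$ positive. We then express this positivity through conditions that can be checked at each vertex.

### 3.1 Positivity

**Lemma 3.1.** *Suppose that every local rule with $\varphi=0$, admissible or not, satisfies*

$$\mathbb E\Big[\lambda_o|x_o|^2-\sum_{v\sim o}J_{ov}\langle x_o,x_v\rangle\Big]\ge0.$$

*Then $M\succeq0$ almost surely.*

*Proof.* Let $P$ be a polynomial. The kernel $\chi(v,z)=P(M)_{zv}$ is bounded, measurable and of finite range. Its conditional expectations given $(B_R(v),v,z)$ are local rules, and they converge to it in $L^2$. By unimodularity, the hypothesis therefore extends to $x_v=P(M)\delta_v$.

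For this labelling it reads $\int tP(t)^2\,d\nu(t)\ge0$, where $\nu$ is the expected spectral measure of $M$ at the root. Since $\nu$ has compact support and $P$ is arbitrary, $\nu$ is carried by $[0,\infty)$. The spectral measure at every vertex is then almost surely carried by $[0,\infty)$. ∎

### 3.2 A message passing algorithm

**Lemma 3.2.** *Suppose that $\eta\preceq M\preceq L$ for constants $\eta,L>0$. There exist a symmetric edge function $s$ with $1-s^2\ge\eta/L$, a vertex function $\kappa\in[1/L,1/\eta]$ and an edge function $F\in[1/L,L^2/\eta^3]$ such that*

$$\lambda_u=\frac1{\kappa_u}\Big(1+\sum_{v\sim u}\frac{s_{uv}^2}{1-s_{uv}^2}\Big),\qquad J_{uv}=\frac{s_{uv}}{(1-s_{uv}^2)\sqrt{\kappa_u\kappa_v}},\tag{2}$$

$$\sum_{z\sim v,\ z\ne u}s_{vz}^2F_{v\to z}\le\Big(1-\frac{\eta^2}{L^2}\Big)F_{u\to v}.\tag{3}$$

*Proof.* Let $M_{u\to v}$ be the restriction of $M$ to the component of $u$ after the edge $uv$ is removed. Define the messages $Z_{u\to v}=(M_{u\to v}^{-1})_{uu}$, and set $\kappa_u=(M^{-1})_{uu}$. Both lie in $[1/L,1/\eta]$. Schur complements give

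$$\frac1{Z_{u\to v}}=\lambda_u-\sum_{z\sim u,\ z\ne v}J_{uz}^2Z_{z\to u},\qquad \frac1{\kappa_u}=\lambda_u-\sum_{z\sim u}J_{uz}^2Z_{z\to u}.$$

Put $s_{uv}=J_{uv}\sqrt{Z_{u\to v}Z_{v\to u}}$. Subtracting the two equations gives $Z_{u\to v}=(1-s_{uv}^2)\kappa_u$. This yields the bound on $s$ and the formula for $J$. It also gives $J_{uv}^2Z_{v\to u}=s_{uv}^2/((1-s_{uv}^2)\kappa_u)$, hence the formula for $\lambda$.

Next, let $\Theta_{v\to u}\in[1,L^2/\eta^2]$ be the squared norm of $M_{v\to u}^{-1}\delta_v/Z_{v\to u}$. This vector equals $1$ at $v$, and equals $J_{vz}M_{z\to v}^{-1}\delta_z$ on the branch of a neighbour $z\ne u$. Therefore

$$\Theta_{v\to u}=1+\sum_{z\sim v,\ z\ne u}J_{vz}^2Z_{z\to v}^2\Theta_{z\to v}.$$

Set $F_{u\to v}=\kappa_v\Theta_{v\to u}$. Since $\kappa_zZ_{v\to z}=\kappa_vZ_{z\to v}$, the left side of (3) equals $\kappa_v(\Theta_{v\to u}-1)$. This proves (3). ∎

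### 3.3 Local certificates

**Definition 3.3.** A *certificate* of depth $R$ consists of numbers $s(c)=s(\bar c)$ and $F(c)>0$ indexed by colours, a function $\rho_v\ge0$ of $t_{R+1}(v)$, and $\theta\in(0,1)$. We require that $\bar r:=\max|s|\cdot\max\rho^2<1$ and that, for every vertex $v$ and every half-edge $h$ at $v$,

$$\rho_v^4\sum_{h'\text{ at }v,\ h'\ne h}s(c(h'))^2F(c(h'))\le\theta\,F(c(\bar h)).\tag{4}$$

A certificate gives an edge $uv$ of colour $c$ the weight $r_{uv}=s(c)\rho_u\rho_v$. For a labelling $y$ of a finite graph, define

$$H(y)=\sum_v|y_v|^2+\sum_{uv\in E}\frac{r_{uv}^2(|y_u|^2+|y_v|^2)-2r_{uv}\langle y_u,y_v\rangle}{1-r_{uv}^2},\qquad m_{u\to v}(y)=\frac{y_u-r_{uv}y_v}{1-r_{uv}^2}.$$

We also write $H$ for the matrix of this quadratic form, so that

$$(Hy)_u=y_u+\sum_{v\sim u}\big(m_{u\to v}(y)-y_u\big).\tag{5}$$

**Proposition 3.4.** *Suppose that $M(\lambda,J)\succeq0$ almost surely, and let $\delta>0$. There exist a certificate and a positive local vertex function $\kappa'$ with the following property. The form $x\mapsto H(x/\sqrt{\kappa'})$ has matrix $M'=M(\lambda',J')$, where*

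$$\mathbb E|\lambda'_o-\lambda_o|+\mathbb E\sum_{v\sim o}|J'_{ov}-J_{ov}|\le\delta.$$

*Proof.* Apply Lemma 3.2 to $M+\eta$ with $\eta=\delta/2$. Replace $s$ and $F$ by their conditional expectations given the colour of depth $R$, and $\kappa$ by its conditional expectation $\kappa'$ given $t_R$. For types and colours of probability zero, choose any values that respect the symmetry of $s$ and the bounds of the lemma.

Let $\theta=1-\eta^2/(2L^2)$. Set $\rho_v=1$ if (4) then holds with this value for all $h$ at $v$, and $\rho_v=0$ otherwise. This defines a certificate.

As $R\to\infty$, the conditional expectations converge almost surely at every vertex and edge. By the margin in (3), each vertex eventually has $\rho_v=1$. The coefficients $\lambda',J'$ are given by (2) with $r,\kappa'$ in place of $s,\kappa$. They are bounded uniformly in $R$ and converge to $\lambda+\eta$ and $J$. Dominated convergence concludes the proof. ∎

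## 4 From infinite to finite: Theorem 1

### 4.1 Certificates on random graphs

Fix a certificate. In a finite graph, let $N_c$ be the number of half-edges of colour $c$. Let $\mu_c(y)$ be the average of $\rho_u\,m_{u\to v}(y)$ over these half-edges, with $\mu_c=0$ if there are none. Put $\beta_c=s(c)^2\max\rho^2/(1-\bar r)$.

**Proposition 4.1.** *Let $G_n$ be uniform given its degree sequence, with degrees at most $\Delta$. Fix $\delta,C_0>0$. With high probability, every labelling $y$ with $|y_v|\le C_0$ satisfies*

$$H(y)+\sum_cN_c\Big(s(c)\langle\mu_c(y),\mu_{\bar c}(y)\rangle+\beta_c|\mu_c(y)|^2\Big)\ge-\delta n.\tag{6}$$

*Proof.* We may take $C_0=1$ and fix the degree sequence, as all estimates are uniform in it. In this proof, $C$ depends only on $\Delta$ and the certificate. Fix a large integer $K$ and a small $\eta>0$. If there are fewer than $\eta n$ edges, (6) is immediate, so we assume there are at least that many.

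*Blocks.* Sort the edges into classes according to the unordered pair $\{c,\bar c\}$. If $c\ne\bar c$, fix one of the two colours in advance and call the half-edges of this colour *tails*. If $c=\bar c$, choose the tail of each edge by a fair coin. The other half-edges are *heads*. In each class with at least $\eta n$ edges, order the edges uniformly at random and cut the list into *blocks* of $K$ edges, leaving fewer than $K$ aside.

We first run this construction on the configuration model, which is the uniform pairing of the half-edges. The *base* records the tails and the heads of each block, together with the oriented edges outside the blocks.

By Lemma 2.2, pairing the tails and heads of a block differently changes neither the colours nor $\rho$. It therefore does not change the probability of the outcome. So, given the base, the pairings inside the blocks are independent uniform bijections.

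Let $\Gamma$ be the bipartite multigraph whose nodes are the vertices and the blocks. It has one link for each half-edge in a block, joining this block to the vertex of the half-edge. It is determined by the base. The next two lemmas are proved in Section 4.2.

**Lemma 4.2.** *There is $c_1>0$ such that, with $k_0=\lfloor c_1\log n\rfloor$, with high probability at most $n^{3/4}$ blocks lie on cycles of $\Gamma$ of length at most $2k_0$.*

Discard these blocks. Each remaining block $i$ has $2K$ distinct vertices. On these vertices, let $\Pi_i$ be the adjacency matrix of its $K$ edges. Let $\bar\Pi_i$ be the symmetric matrix with entry $1/K$ between each tail and each head, and zero elsewhere. Writing $c$ for the colour of the tails and $\rho$ for the diagonal matrix of the $\rho_v$, set

$$W_i=s(c)\,\rho(\Pi_i-\bar\Pi_i)\rho,\qquad \widehat H=I+\sum_i\big((I+W_i)^{-1}-I\big).$$

Each term of the sum acts on the vertices of its block. The inverses exist because $\|W_i\|\le\bar r<1$.

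**Lemma 4.3.** *With high probability, $\widehat H$ is positive definite.*

For bounded degrees and a diverging number of edges, the configuration model is simple with probability bounded away from zero [3]. Given simplicity, it is uniform. Both lemmas thus hold for $G_n$. With high probability, $G_n$ is then such that both conclusions hold with conditional probability at least $1/2$ over the choice of blocks. Fix such a graph, and fix $y$.

*Comparison of $\widehat H$ and $H$.* For a remaining block, put $\Phi=I+s(c)\rho\Pi_i\rho$ and $\Psi=s(c)\rho\bar\Pi_i\rho$, so that $I+W_i=\Phi-\Psi$. The form of $\Phi^{-1}-I$ is the sum of the edge terms of $H$ in this block. The vector $m=\Phi^{-1}y$ has entries $m_{u\to v}(y)$, and

$$\langle y,(I+W_i)^{-1}y\rangle-\langle y,\Phi^{-1}y\rangle=\langle m,\Psi m\rangle+\langle\Psi m,(I+W_i)^{-1}\Psi m\rangle .$$

Let $\xi_i^-$ and $\xi_i^+$ be the averages of $\rho m$ over the tails and over the heads. The right side is at most

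$$K\Big(2s(c)\langle\xi_i^-,\xi_i^+\rangle+\beta_c\big(|\xi_i^-|^2+|\xi_i^+|^2\big)\Big).\tag{7}$$

Since $y$ was fixed before the blocks, $\xi_i^-$ is an average of $K$ bounded vectors sampled without replacement, and its mean is $\mu_c(y)$. Hence $\mathbb E|\xi_i^--\mu_c|^2\le C/K$, and likewise for $\xi_i^+$ and $\mu_{\bar c}$.

By Markov's inequality, some choice of blocks satisfies the conclusions of both lemmas and also

$$\sum_iK\big(|\xi_i^--\mu_c|+|\xi_i^+-\mu_{\bar c}|\big)\le Cn/\sqrt K.$$

For this choice, at most $C\eta n+o(n)$ edges lie outside the remaining blocks. Summing (7), we get

$$0\le\langle y,\widehat Hy\rangle\le H(y)+\sum_cN_c\big(s(c)\langle\mu_c,\mu_{\bar c}\rangle+\beta_c|\mu_c|^2\big)+C\big(\eta+K^{-1/2}\big)n+o(n).$$

Taking $\eta$ small and $K$ large gives (6). ∎

### 4.2 Proof of the technical lemmas

In this subsection, constants may also depend on $K$ and $\eta$.

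*Proof of Lemma 4.2.* A cycle of length $2k$ in $\Gamma$ passes through $k$ distinct blocks. It enters the $j$-th by a half-edge $h_j$ and leaves it by a half-edge $h_j'$, which shares its vertex with $h_{j+1}$. Call the $j$-th step a *jump* if $h'_j\ne\bar h_j$. Let $N$ be the number of half-edges, and take $k\le\log n$.

A cycle without jumps is a cycle of the multigraph. The expected number of these is at most $(N\Delta)^k/(N-2k)^k\le(2\Delta)^k$.

Given the multigraph, there are at most $(2\Delta)^kN^q$ candidate sequences with $q\ge1$ jumps. Each requires $q$ disjoint pairs of edges to fall in common blocks. This has probability at most $(K/(\eta n-2k))^q$.

Since $N\le\Delta n$, the expected number of cycles of length $2k$ is at most $C^k$. Choose $c_1\le 1$ so that $\sum_{k\le k_0}kC^k\le\sqrt n$ for large $n$, and apply Markov's inequality. ∎

*Proof of Lemma 4.3.* Condition on the base and remove the discarded blocks from $\Gamma$, which then has girth greater than $2k_0$. Define a matrix $\mathcal B$ indexed by the links $(v,i)$ of $\Gamma$:

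$$\mathcal B_{(v,i),(u,j)}=W_j(v,u)\,\mathbf 1\{v\in j,\ j\ne i\}.$$

*Step 1: reduction to the spectral radius.* For $t\in[0,1]$, define $\widehat H_t$ with $tW_i$ in place of $W_i$. Suppose that $\widehat H_tx=0$, and put $m_i=(I+tW_i)^{-1}x$ on block $i$. Then

$$x_v-m_i(v)=t(W_im_i)(v),\qquad x_v=t\sum_{j\ni v}(W_jm_j)(v).$$

Subtracting gives $m=t\mathcal Bm$. If $\mathcal B$ has spectral radius less than $1$, then $m=0$, hence $x=0$. In that case $\widehat H_t$ is never singular. Since $\widehat H_0=I$, the matrix $\widehat H$ is positive definite.

It thus suffices to show that $\mathbb E\|\mathcal B^\ell\|_{\rm F}^2\to0$ for some $\ell=\ell(n)$. Put $\theta_1=\max(\bar r,\sqrt\theta)<1$, and take $\ell$ of order $\log n$ with $\theta_1^{2\ell}\le n^{-2}$.

Give a non-backtracking walk $\mathbf w=(v_0,i_1,v_1,\dots,i_\ell,v_\ell)$ in $\Gamma$ the weight $W(\mathbf w)=\prod_jW_{i_j}(v_{j-1},v_j)$. Expanding the Frobenius norm,

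$$\mathbb E\|\mathcal B^\ell\|_{\rm F}^2\le\Delta\sum_{\mathbf w,\mathbf w'}\big|\mathbb E\,W(\mathbf w)W(\mathbf w')\big|,\tag{8}$$

where the two walks have the same first vertex and the same last vertex.

*Step 2: shapes.* Cut the two walks into a bounded number of pieces of length at most $k_0$. By the girth condition, each piece is a path, and the intersection of two pieces is empty or a path.

Call a node *special* if it is an endpoint of a piece or of such an intersection. The number of special nodes is bounded, and so is the number of visits to them. Every other visited node has degree two in the union of the walks. This union therefore splits into a bounded number of *chains*, which are paths joining special nodes through non-special ones. Each walk is a concatenation of a bounded number of chains.

The *shape* of the pair records the abstract multigraph of chains, which of its nodes are blocks, the chain lengths and the two itineraries. There are at most $\ell^C$ shapes.

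Suppose that chain $q$ has $k_q$ interior blocks and is traversed $\nu_q$ times in total. Counting the visits to blocks gives

$$\sum_q\nu_qk_q\ge2\ell-C.\tag{9}$$

*Step 3: the contribution of one shape.* The blocks are independent, and we bound the factors coming from special blocks by $1$. An interior block $i$ of chain $q$, with neighbours $u,v$ in the chain, contributes $|\mathbb E\,W_i(u,v)^{\nu_q}|$.

This factor vanishes if $\nu_q=1$, or if $u$ and $v$ are on the same side of the block. Otherwise it is at most

$$\bar r^{\,\nu_q-2}\,s(c)^2\rho_u^2\rho_v^2/K.$$

Now sum over all non-backtracking embeddings of one chain, starting from a given node. In each interior block, the factor $1/K$ averages over the $K$ possible exits. If the block was entered through a half-edge of colour $c$, then every exit $h$ satisfies $c(\bar h)=c$. We may therefore apply (4) at each vertex between two interior blocks, starting from the far end of the chain.

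The two ends of the chain cost a constant, because $F$ is bounded above and below and $\Gamma$ has bounded degrees. The sum is thus at most

$$C\,\bar r^{\,(\nu_q-2)k_q}\theta^{k_q}\le C\theta_1^{\nu_qk_q}.$$

When $k_q=0$, the sum is bounded by $C$ for every $\nu_q$.

Choose $v_0$ in at most $n$ ways, and embed the chains in order of first traversal. Dropping the constraints of injectivity and of prescribed final nodes only increases the sum. By (9), each shape contributes at most $Cn\theta_1^{2\ell}$. So (8) is at most $C\ell^C/n$, which tends to zero. ∎

### 4.3 Combining everything

*Proof of Theorem 1.* By (1), it remains to bound $\mathrm{OPT}(G_n)$ from above. Steps 1 to 3 assume bounded degrees.

*Step 1: statistics.* To a local rule, admissible or not, associate

$$S=(S_1,S_2,S_3,S_4)=\big(|x_o|^2,\ \langle e,x_o\rangle,\ \langle x_o,x_v\rangle,\ |\mathbb E\varphi(o)|^2\big).$$

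This is an element of the Banach space formed by two $L^1$ spaces of vertex functions, the $L^1$ space of symmetric edge functions, and $\mathbb R$. Let $\mathcal S$ be the set of all such statistics.

The set $\mathcal S$ is convex. Indeed, we can mix the Gram matrices of $e$ and the finitely many values of $\varphi$, and take a weighted direct sum of the kernels $\chi$. Direct sums also show that $\mathcal S$ is stable under adding the statistics of any rule with $\varphi=0$. The value of a rule is the Lipschitz functional

$$\mathcal V(S)=\mathbb E\Big[a(S_1,S_2)+\frac12\sum_{v\sim o}b(S_3)\Big]-\gamma S_4 .$$

Let $x^n$ be an optimal labelling of $G_n$. Pass to a subsequence along which $\mathbb E\,\mathrm{OPT}(G_n)$ tends to its upper limit. By compactness, we may also assume that $\mathbb E|n^{-1}\sum_vx_v^n|^2$ has a limit $S_4^*$, and that the uniformly rooted graph converges in law together with the marks $|x_v^n|^2$, $\langle e,x_v^n\rangle$ and $\langle x_u^n,x_v^n\rangle$.

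Let $S_1^*,S_2^*,S_3^*$ be the conditional expectations of the limiting marks given the tree, rooted at a vertex or an edge as appropriate. Jensen's inequality gives

$$\limsup_n\mathbb E\,\mathrm{OPT}(G_n)\le\mathcal V(S^*).\tag{10}$$

*Step 2: $S^*$ lies in the closure of $\mathcal S$.* Suppose not. By the Hahn–Banach theorem, there are bounded functions $\lambda,g,J$ and numbers $\zeta\in\mathbb R$, $\delta>0$ such that

$$\Lambda(S)=\mathbb E\Big[\lambda_oS_1+g_oS_2-\sum_{v\sim o}J_{ov}S_3\Big]+\zeta S_4$$

satisfies $\inf_{\mathcal S}\Lambda\ge\Lambda(S^*)+5\delta$. The statistics of rules with $\varphi=0$ form a cone, on which $\Lambda$ must be nonnegative. By Lemma 3.1, $M(\lambda,J)\succeq0$.

Apply Proposition 3.4, and approximate $g$ by a local function $g'$. This gives a functional $\Lambda'$ that differs from $\Lambda$ by at most $\delta$ on $S^*$ and on the statistics of admissible rules. Its finite analogue is

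$$\Lambda'_n(x)=\frac1n\langle x,M'x\rangle+\frac1n\sum_vg'_v\langle e,x_v\rangle+\zeta\Big|\frac1n\sum_vx_v\Big|^2,$$

and $\mathbb E\Lambda'_n(x^n)\to\Lambda'(S^*)$.

Choose $R_0$ so large that $\lambda'$, $g'$ and $J'$ are determined by types and colours of depth $R_0$. We also require that the coefficient of $z_v$ in each $N_c\mu_c(z/\sqrt{\kappa'})$ be a function of $t_{R_0}(v)$.

Let $P_j$ be the orthogonal projection that averages a labelling over vertices of equal type $t_j$, for the norm $\|x\|^2=n^{-1}\sum_v|x_v|^2$. Write $x=x^n$ and fix a large integer $T$. The increments $P_{j+1}x-P_jx$ are orthogonal, so some $j\in[R_0,R_0+T)$ satisfies $\|P_{j+1}x-P_jx\|^2\le1/T$.

Put $\varphi=P_{j+1}x$ and $z=x-\varphi$. The labelling $M'P_jx$ is a function of $t_{j+1}$, so it is orthogonal to $z$. Moreover, $z$ contributes to neither of the last two terms of $\Lambda'_n$. Therefore

$$\Lambda'_n(x)\ge\Lambda'_n(\varphi)+\frac1nH\big(z/\sqrt{\kappa'}\big)-\frac{2\|M'\|}{\sqrt T}.$$

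We bound the three terms in turn.

- Extended by zero to the missing types, $\varphi$ is an admissible local rule. The empirical law of $t_{R_0+T+1}$ converges in probability, so $\Lambda'_n(\varphi)$ differs from the value of $\Lambda'$ at this rule by $o(1)$, uniformly in $\varphi$. Hence $\Lambda'_n(\varphi)\ge\inf_{\mathcal S}\Lambda-\delta-o(1)$.
- All the averages $\mu_c(z/\sqrt{\kappa'})$ vanish. By Proposition 4.1, the second term is at least $-\delta$ with high probability.
- The third term is at least $-\delta$ if $T$ is large, since $\|M'\|$ is bounded uniformly in $n$.

Since $\Lambda'_n(x^n)$ is bounded, taking expectations gives $\Lambda'(S^*)\ge\inf_{\mathcal S}\Lambda-3\delta$. Hence $\Lambda(S^*)\ge\inf_{\mathcal S}\Lambda-4\delta$, a contradiction.

*Step 3: normalisation.* Take rules whose statistics tend to $S^*$, and replace $x_v$ by $\tilde x_v=x_v/\max(1,|x_v|)$. The new rules are admissible. Since $S_1^*\le1$,

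$$\mathbb E|x_o-\tilde x_o|^2\le\mathbb E(|x_o|^2-1)_+\to0.$$

By the Cauchy–Schwarz inequality and unimodularity, their statistics also tend to $S^*$. So $\mathcal V(S^*)\le\mathrm{OPT}_{\rm loc}(\mathbb T)$. Together with (10), (1) and the boundedness of $\mathrm{OPT}(G_n)$, this proves the theorem for bounded degrees.

*Step 4: unbounded degrees.* Let $G_n^\Delta$ be obtained by deleting all edges incident to vertices of degree greater than $\Delta$. Given the original degrees and the deleted edges, it is uniform with its own degree sequence. It also converges locally in probability, so Steps 1 to 3 apply to it.

The deletion changes the value of every admissible labelling by at most $C\,\mathbb E[\deg(o)\mathbf 1_{\deg(o)>\Delta}]+o(1)$, where $C=\max_{[-1,1]}|b|$. A rule of depth $R$ applied to $G_n^\Delta$ is a rule of depth $R+1$ on $G_n$. Taking $\Delta$ large, we obtain for every $\delta>0$ a rule within $\delta$ of $\mathrm{OPT}(G_n)$ with high probability. By (1), the theorem follows. ∎

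## 5 Applications

### 5.1 Cuts and the theta function

*Proof of Corollary 1.* For $\mathrm{SDP}^\pm$, take $a=0$ and $b(w)=\pm2w$, with $\gamma=d$ for the plus sign and $\gamma=0$ for the minus sign. An admissible labelling can be completed to unit vectors by giving each vertex a private coordinate. Hence $|\mathrm{SDP}^\pm(G)-n\,\mathrm{OPT}(G)|\le d$.

By [16], $\vartheta(G)$ is the maximum of $\sum_v\langle e,u_v\rangle^2$ over unit vectors $u_v$ that are orthogonal across every edge. Take $a(p,p')=2p'-p$, $b(w)=-2|w|$ and $\gamma=0$. The choice $x_v=\langle e,u_v\rangle u_v$ shows that $n\,\mathrm{OPT}\ge\vartheta$.

Conversely, given $x$, add a coordinate for each edge $uv$. Give $u$ and $v$ entries of absolute value $|\langle x_u,x_v\rangle|^{1/2}$ in this coordinate, with signs that cancel the scalar product. The new vectors $x'_v$ are orthogonal across edges, and

$$n\,\mathrm{val}(G,x)=\sum_v\big(2\langle e,x'_v\rangle-|x'_v|^2\big)\le\sum_{v:\,x'_v\ne0}\big\langle e,x'_v/|x'_v|\big\rangle^2\le\vartheta(G).$$

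So $\vartheta=n\,\mathrm{OPT}$, and Theorem 1 applies to all three programs. ∎

### 5.2 Large degrees: Theorem 2

Let $\varepsilon=\pm1$ be the sign of the program. For a Poisson variable $P$ of mean $d$ and fixed $j,\alpha$, Taylor's formula gives

$$\mathbb E\max(P+j,d/2)^\alpha=d^\alpha\Big(1+\frac{\alpha j+\alpha(\alpha-1)/2}{d}+O(d^{-2})\Big).\tag{11}$$

The size-biased degree has the law of $P+1$.

*Lower bound.* Let $L=\lceil d^2\rceil$. For $z$ at distance $k\in[1,L]$ from $v$, let $p_v(z)$ be the probability that a non-backtracking walk from $v$, killed at leaves, is at $z$ at time $k$. Take $\varphi=0$ and $\chi(v,z)=\varepsilon^k\sqrt{p_v(z)/L}$, with $\chi=0$ in all other cases and when the ball is not a tree. This rule is admissible, and all terms of $\varepsilon\langle x_u,x_v\rangle$ are nonnegative for $u\sim v$.

Let $z$ lie on the side of $v$, at distance $k\in[1,L-1]$ from it. Let $q(z)$ be the probability that a walk which has just crossed $u\to v$ reaches $z$. Then

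$$p_u(z)=\frac{q(z)}{\deg u},\qquad p_v(z)=q(z)\Big(1-\frac1{\deg v}\Big).$$

Averaged over the tree, the walk is killed with probability $e^{-d}$ at each step. Summing over both sides of the edge,

$$\mathrm{sdp}^\pm(d)\ge2d\Big(1-\frac1L\Big)\hat{\mathbb E}\big[\deg^{-1/2}\big]\,\hat{\mathbb E}\big[(1-1/\deg)^{1/2}\big]-2dLe^{-d}.$$

By (11), this is $2\sqrt d-\frac5{4\sqrt d}+O(d^{-3/2})$.

*Upper bound.* Fix a large $d$ and work on $G_n^\Delta$. Its limit is a UBGW tree whose degree law tends to the Poisson law, with all moments, as $\Delta\to\infty$. For $\theta<1$, set

$$D_v=\max(\deg v-1,d/2),\qquad \sigma_v=\sqrt{\theta/D_v}\le1/2 .$$

At depth $0$ there is a single colour. The choices $s=\varepsilon$, $F=1$ and $\rho_v=\sqrt{\sigma_v}$ define a certificate with $\bar r\le1/2$.

Given unit vectors $x_v$ with Gram matrix $X$, put $f_v=\sqrt{\sigma_v/(1-\sigma_v^2)}$ and $y_v=x_v/f_v$. Direct substitution gives

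$$H(y)=\sum_v\Big(\frac1{\sigma_v}+(\deg v-1)\sigma_v\Big)-2\varepsilon\sum_{uv\in E}\omega_{uv}\langle x_u,x_v\rangle,$$

where $\omega_{uv}\ge0$ and $\omega_{uv}^2=1-(\sigma_u-\sigma_v)^2/(1-\sigma_u\sigma_v)^2$. Since $0\le1-\omega_{uv}\le2(\sigma_u-\sigma_v)^2$,

$$\varepsilon\langle A,X\rangle\le\sum_v\Big(\frac1{\sigma_v}+(\deg v-1)\sigma_v\Big)+4\sum_{uv\in E}(\sigma_u-\sigma_v)^2-H(y).\tag{12}$$

For $\varepsilon=-1$, the sum over colours in (6) is nonpositive, because $\beta_c\le1$. So $H(y)\ge-\delta n$ with high probability. For $\varepsilon=1$ we use the following lemma.

**Lemma 5.1.** *Let $\varepsilon=1$ and let $d$ be large. If $\Delta$ is large enough and $\theta$ is close enough to $1$, then for every $\delta>0$, with high probability, all families of unit vectors satisfy*

$$H(y)\ge-\frac dn\Big|\sum_vx_v\Big|^2-\delta n.$$

Insert these bounds in (12). Let $n\to\infty$, then $\delta\to0$, and finally $\theta\to1$ and $\Delta\to\infty$. We obtain

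$$\mathrm{sdp}^\pm(d)\le2\,\mathbb E\sqrt{\max(P-1,d/2)}+4d\,\mathrm{Var}\big(\max(P,d/2)^{-1/2}\big).$$

By (11), the first term is $2\sqrt d-\frac5{4\sqrt d}+O(d^{-3/2})$ and the second is $O(1/d)$. This proves Theorem 2. ∎

*Proof of Lemma 5.1.* We first solve $H\psi=f$ on the limiting tree, where $H$ acts by (5). On the tree, write $\mu(\psi)$ for the mean of $\rho_um_{u\to v}(\psi)$ under the normalised edge measure.

The function $\psi_0=\rho+1/\rho$ satisfies $m_{u\to v}(\psi_0)=1/\rho_u$. Hence $\mu(\psi_0)=1$ and $H\psi_0=\psi_0-\rho\deg$. Set

$$c_0=\frac{\hat{\mathbb E}[\rho f]}{1-\hat{\mathbb E}[(\deg-1)\sigma]},\qquad f'=f-c_0H\psi_0 .$$

For large $d$ and the stated range of $\Delta$ and $\theta$, the denominator is negative, so $c_0<0$. The function $f'$ depends only on the degree, and $\hat{\mathbb E}[\rho f']=0$.

Let $\psi_1(u)$ be the sum over all $z$ of $f'(z)$ times the product of the weights $r$ along the path from $u$ to $z$, grouped by distance. For $k\ge1$, the terms at distance $k$ are independent and centred given the degrees at smaller distances. As $(\deg-1)\rho^4\le\theta$, their sum has second moment $O(\theta^k)$. So the series converges in $L^2$.

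The quantity $m_{u\to v}(\psi_1)$ is the same sum restricted to the side of $u$. It follows from (5) and the centring that

$$H\psi_1=f',\qquad \mu(\psi_1)=0,\qquad \mathbb E[f\psi_1]=\mathbb E[ff'].$$

Thus $\psi=c_0\psi_0+\psi_1$ satisfies $H\psi=f$ and $\mu(\psi)=c_0$, and

$$Q:=\mathbb E[f\psi]=\mathbb E[f^2]-\frac{\mathbb E[\deg]\,\hat{\mathbb E}[\rho f]^2}{\hat{\mathbb E}[(\deg-1)\sigma]-1}.$$

For $\theta=1$ and Poisson degrees, (11) gives, up to relative errors $O(d^{-2})$,

$$\mathbb E[f^2]=\frac{1+\frac{15}{8d}}{\sqrt d},\qquad \hat{\mathbb E}[\rho f]=\frac{1+\frac7{8d}}{\sqrt d},\qquad \hat{\mathbb E}[(\deg-1)\sigma]=\sqrt d\Big(1-\frac1{8d}\Big).$$

In that case $Q=-d^{-1}-d^{-3/2}+O(d^{-2})$. By continuity, $Q<-1/d$ for the parameters of the lemma.

Approximate $\psi$ in $L^2$ by a local function $\psi'$, and evaluate $\psi'$ on $G_n^\Delta$. If the approximation is good enough, then with high probability $H\psi'$ is close to $f$ in mean square, $\mu(\psi')$ is close to $c_0$, and $H(\psi')/n$ is close to $Q$.

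Put $t=\mu(y)/c_0$, a vector bounded independently of the approximation. Then $\mu(y-t\psi')$ is small, so Proposition 4.1 gives $H(y-t\psi')\ge-\delta n/2$. Expanding, and using $f_vy_v=x_v$,

$$H(y)\ge2\Big\langle t,\sum_vx_v\Big\rangle+n|Q|\,|t|^2-\delta n\ge-\frac1{n|Q|}\Big|\sum_vx_v\Big|^2-\delta n .$$

Since $|Q|>1/d$, the lemma follows. ∎

## 6 Extensions

We close with two directions that are not settled here.

### 6.1 Stochastic block models

Adding vertex marks to the types should extend Theorem 1 to block models, with local rules that can read the hidden communities. The detection threshold of the semidefinite program, studied by the cavity method in [14], would then be given by a variational problem on a tree.

### 6.2 The shared coordinates

The rules used for Theorem 2 have $\varphi=0$, so they need no common seed. For fixed $d$, we do not know how many dimensions $\varphi$ needs. If one always suffices for the cut programs, the seed can be removed there as well.
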